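\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{nb}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dist}{dist}

\title{\bf The blow-up rate and profile for wave equations with exponential-type nonlinearities in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $\p_t^2u-\Delta u=f(u)$ on $\R^2$ for $f(u)=e^u$, which is energy-critical, and for a class of log-concave nonlinearities which grow faster than every power and have no scale invariance, such as $u^je^u$ and $e^{\sqrt u}$. With no condition of size, sign or symmetry on the data, we prove that blow-up occurs at the rate of the associated ODE, with the exact constant. For $f(u)=e^u$ this reads $(\bar T-t)^2\|e^{u(t)}\|_{L^\infty}\to2$. Every first singularity has the ODE profile. The points with this profile form an open set, dense among the non-characteristic points, on which the blow-up surface is $C^1$. The proof rests on a new Lyapunov functional, whose dissipation is carried by the exterior of the light cone, and on a Liouville theorem.
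\end{abstract}

\section{Introduction}

\subsection{Motivation of the problem}

We consider the Cauchy problem
\begin{equation}\label{eq}
\p_t^2u-\Delta u=f(u),\quad x\in\R^2,\qquad (u,\p_tu)|_{t=0}\in C^2(\R^2)\times C^1(\R^2),
\end{equation}
under the following assumption.

\medskip\noindent
{\bf (H)} \emph{$f\in C^1(\R)$ and $f\ge0$. For large $u$, $f$ is $C^2$, $f'>0$, and the derivative of $\ell=f/f'$ is nonincreasing and tends to $0$.}
\medskip

Thus $f$ is eventually log-concave and grows faster than every power. The main example is $e^u$. Others are given, for large $u$, by
\[
u^je^u\ (j\ge0),\qquad u^je^{u^\alpha}\ (j\in\R,\ 0<\alpha<1),\qquad e^{(\log u)^\alpha}\ (\alpha>1).
\]
We put $F(u)=\int_0^uf$ and define $v(\tau)$, for small $\tau>0$, by $\int_{v(\tau)}^\infty(2F)^{-1/2}=\tau$. Then $v(T-t)$ solves the ODE $u''=f(u)$ and blows up at time $T$.

Let $E(x,t)=(2\pi)^{-1}(t^2-|x|^2)^{-1/2}1_{|x|<t}$, and let $u_L$ be the free wave with the data of $u$. The equation $u=u_L+E*(1_{t>0}f(u))$ has a unique $C^1$ solution on a maximal influence domain
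\[
D=\{0\le t<T(x)\},
\]
where $T\equiv\infty$ or $T$ is $1$-Lipschitz (see \cite{Al}). We have $u\ge u_L$. Truncating $f$ gives the usual continuation criterion: if $u$ is bounded above on the intersection of $D$ with an open backward light cone, then the part of that cone in $\{t\ge0\}$ lies in $D$. A point $x_0$ is \emph{non-characteristic} if $T(x)\ge T(x_0)-\delta_0|x-x_0|$ near $x_0$, for some $\delta_0<1$.

\medskip

Does every solution blow up like the ODE? For $f(u)=|u|^{p-1}u$ in dimension $N$, Merle and Zaag \cite{MZ03,MZ05a,MZ05b} obtained the ODE rate, in the local energy norm, for $p\le p_c=1+4/(N-1)$. They used the Lyapunov functional of Antonini and Merle \cite{AM}. Hamza and Zaag asked whether scale invariance is essential for this. They showed in \cite{HZ20,HZ21} that it is not, by treating $|u|^{p-1}u\log^a(2+u^2)$ with $p<p_c$. That work, continued in \cite{RZ,Ha,HZ26}, is the starting point of the present paper. Above $p_c$ the functional of \cite{AM} is no longer available. Upper bounds weaker than the ODE rate were found in \cite{KSV,HZ13,HZ25}, and a conditional result in \cite{Ka}; see the survey \cite{Za}.

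For $f(u)=e^u$ the blow-up rate is known in one space dimension, by work of Godin \cite{Go} and of Azaiez, Masmoudi and Zaag \cite{AMZ}. In higher dimensions, solutions with ODE blow-up were constructed by Kichenassamy and Littman \cite{KL}; their stability is studied in \cite{Ki} (see \cite{MZ15,Os,KaLi} for powers). Caffarelli and Friedman \cite{CF} proved that the blow-up surface is $C^1$ for $N\le3$ and nonnegative power-like $f$, under conditions on the data which make the solution monotone. To our knowledge, the blow-up rate of a general solution was not known in any dimension $N\ge2$ for any nonlinearity growing faster than all powers.

\medskip

These nonlinearities lie beyond the whole superconformal range, and there is a further obstacle. In the plane, the scaling $u(\lambda x,\lambda t)+2\log\lambda$ of $\p_t^2u-\Delta u=e^u$ preserves the energy, and the equation has the stationary solutions
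\[
\log\frac{8\lambda^2}{(\lambda^2+|x|^2)^2}.
\]
For the energy-critical power in $\R^3$, stationary solutions can concentrate faster than the ODE rate \cite{KST}. We show that for \eqref{eq} this never happens at the first blow-up time, with or without scale invariance.

\subsection{Strategy of the proof}

From now on, except in Theorems \ref{t2} and \ref{t3}, \emph{we reverse time, so that the singularity is approached as $t\downarrow0$}. We write $\p=(\p_t,\nabla)$, $\Box=\p_t^2-\Delta$, $y=x/t$, $r=|y|$, and
\begin{equation}\label{weights}
k(y)=\frac{1_{r>1}}{r^2\sqrt{r^2-1}},\qquad \chi(x,t)=\int_r^\infty k(s)\frac{ds}s,\qquad q=\p_t\chi=\frac{k(y)}t .
\end{equation}

The derivative of the energy weighted by $\chi$ is an average of the fluxes through the spacelike cones $|x|=rt$, $r>1$. Its only term of the wrong sign is $\int qF(u)$. For the exponential this equals $\int q\,\Box u$, which is \emph{linear} in $u$. The weight is chosen so that this linear term completes a square. The result is a Lyapunov functional which controls all first derivatives of $u-\log(2/t^2)$ outside the light cone. It plays the part of the Giga--Kohn energy \cite{GK}, and it leads to a Liouville theorem in the spirit of Merle and Zaag \cite{MZ98,MZ08}.

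For general $f$ we follow the order of \cite{HZ21}: first a rough bound, then a perturbed Lyapunov functional, then the sharp bound. Three points need new arguments.

\begin{itemize}
\item Since $k\notin L^2$, errors near the light cone cannot be estimated by the energy. We let the amplitude of the linear term depend on the null variable $|x|-t$, and we use the sign of $f$.
\item The functional does not control the energy where $u$ is far below the ODE solution. This is the situation around a concentrating stationary solution. We show separately that the energy cannot grow in that regime.
\item These estimates are averaged in time. To remove the average we apply the functional at \emph{regular} points, where it must dissipate a fixed amount at every small scale.
\end{itemize}

The Liouville theorem then identifies the profile. For the regularity of the surface we use the positivity of $E$, an idea due to Caffarelli and Friedman \cite{CF}.

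\subsection{Statement of the results}

For $r>1$ and $\xi=(\xi_0,\xi')\in\R^{1+2}$, define the positive definite form
\[
\|\xi\|^2=\tfrac12|\xi|^2+r^{-2}\xi_0\,y\cdot\xi'.
\]
Let $\kappa=3k+y\cdot\nabla k$. This is a distribution of order one on $\R^2$, equal to $-k/(r^2-1)=O(r^{-5})$ for $r>1$. Note that $(\kappa,1)=\int k\,dy=\pi^2$.

\begin{thm}[Lyapunov functional and Liouville theorem]\label{t1}
Let $u\in C^1(\R^2\times I)$ solve $\Box u=e^u$, where $I\subset(0,\infty)$ is an interval. Assume that $e^u$ and $\p u$ are bounded for $t$ in compact subsets of $I$, and put $w=u-\log(2/t^2)$.

{\rm i)} The functional
\[
L(t)=\int\chi\Big(\frac12|\p u|^2-e^u\Big)dx+\int q\,\p_tw\,dx+\big(\kappa,w(t\,\cdot,t)\big)
\]
satisfies $L'(t)=\int q\,\|\p w\|^2dx$.

{\rm ii)} If $I=(0,\infty)$ and $|\p u|^2+e^u\le Ct^{-2}$, then $u=\log\big(2/(t+T)^2\big)$ for some $T\ge0$.
\end{thm}

The next two theorems are the main results. They are stated in the original time direction.

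\begin{thm}[Blow-up rate]\label{t2}
Assume {\rm(H)}. Let $u$ solve \eqref{eq} with data whose $C^2\times C^1$ norm is finite, and suppose that its maximal time of existence $\bar T$ in $L^\infty(\R^2)$ is finite. Then, as $\tau=\bar T-t\to0$,
\[
\sup_xu(x,t)=v(\tau)+o\big(\ell(v(\tau))\big),\qquad \|\p_tu(t)\|_{L^\infty}\sim|v'(\tau)|,\qquad\|\nabla u(t)\|_{L^\infty}=o(|v'(\tau)|).
\]
In particular, $(\bar T-t)^2\|e^{u(t)}\|_{L^\infty}\to2$ if $f(u)=e^u$.
\end{thm}

We call $x_0$ an \emph{ODE point} if $T$ is differentiable at $x_0$, its gradient $d$ there satisfies $|d|<1$, and, with $\tau=(T(x_0)+d\cdot(x-x_0)-t)/\sqrt{1-|d|^2}$,
\begin{equation}\label{profile}
u=v(\tau)+o\big(\ell(v(\tau))\big),\qquad \p u=v'(\tau)\big(\p\tau+o(1)\big)\qquad\text{as }\tau\downarrow0,
\end{equation}
uniformly in $\{|x-x_0|\le R\tau\}$ for every $R$.

\begin{thm}[Blow-up profile and blow-up surface]\label{t3}
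Assume {\rm(H)}. Let $u$ solve \eqref{eq} with $T\not\equiv\infty$, and let $\mathcal R$ be its set of ODE points.

{\rm i)} If $T-\phi$ has a local minimum at $x_0$ for some $\phi\in C^2$ with $|\nabla\phi(x_0)|<1$, then $x_0\in\mathcal R$. In particular, every local minimum of $T$ is an ODE point.

{\rm ii)} $\mathcal R$ is open and $T\in C^1(\mathcal R)$.

{\rm iii)} $\mathcal R$ is dense in the set of non-characteristic points.
\end{thm}

\begin{nb}
The first estimate of Theorem \ref{t2} is equivalent to $(\bar T-t)^2f'(\sup_x u)\to2$. It is much stronger than $\sup_xu\sim v(\bar T-t)$, which would not exclude concentration.
\end{nb}

\begin{nb}
We do not prove that every non-characteristic point belongs to $\mathcal R$. Nor do we treat growth faster than exponential, or sign-changing nonlinearities such as $\sinh u$.
\end{nb}

Section \ref{s2} proves Theorem \ref{t1}. Section \ref{s3} gives the upper bound at the ODE rate, and Section \ref{s4} proves Theorems \ref{t2} and \ref{t3}. The elementary properties of $f$ are collected in the Appendix.

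\medskip

We write $\langle\xi,\eta\rangle=\xi_0\eta_0-\xi'\cdot\eta'$ and $\Div\xi=\p_t\xi_0-\operatorname{div}\xi'$, and $\langle y\rangle=(1+|y|^2)^{1/2}$. In reversed time, the domain of dependence of $z=(x,t)$ and the Duhamel operator are
\[
\mathcal C(z)=\{(x',t'):|x'-x|\le t'-t\},\qquad \I g(z)=\int_{\mathcal C(z)}E(z'-z)g(z')\,dz' .
\]
With $\mathsf e=\frac12|\p u|^2-F(u)$, conservation of energy reads
\begin{equation}\label{energy}
\iint\big(\psi_t\,\mathsf e-u_t\nabla\psi\cdot\nabla u\big)\,dx\,dt=0 .
\end{equation}
The integral identities below involve only $u$, $\p u$ and $\Box u$, which are continuous, so they are justified by mollification.

\section{Proof of Theorem \ref{t1}}\label{s2}

\subsection{The Lyapunov functional}

Since $\nabla\chi=-qy/r^2$, we have, for $h\in\R$,
\begin{equation}\label{square}
\chi_t\,\mathsf e-u_t\nabla\chi\cdot\nabla u=q\big(\|\p u\|^2-F(u)\big),\qquad
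q\|\xi+(h,0)\|^2=q\|\xi\|^2+h\langle\p\chi,\xi\rangle+\tfrac12qh^2 .
\end{equation}
The function $k$ solves $(r^2-1)k'=(2/r-3r)k$. This holds in distributions, because $(r^2-1)k$ is absolutely continuous. Equivalently $2k/r+k'=r\kappa$, and hence
\begin{equation}\label{key}
\frac2t\p\chi-\p q=\frac{\kappa(y)}{t^2}(1,-y),\qquad\qquad\Box q=\Div\Big(\frac2t\p\chi\Big).
\end{equation}

\noindent\emph{Proof of i).} Take $F=e^u$. We have $\p u=\p w-(2/t,0)$ and $e^u=\Box w+2/t^2$. So \eqref{energy} and \eqref{square} give
\[
\frac d{dt}\int\chi\mathsf e\,dx=\int\Big(q\|\p w\|^2-\frac2t\langle\p\chi,\p w\rangle-q\,\Box w\Big)dx .
\]
On the other hand, by \eqref{key},
\[
\int\Big(q\,\Box w+\frac2t\langle\p\chi,\p w\rangle\Big)dx=\frac d{dt}\int qw_t\,dx+\int\frac{\kappa(y)}{t^2}(w_t+y\cdot\nabla w)\,dx .
\]
The last term is $\frac d{dt}(\kappa,w(t\,\cdot,t))$. There is no contribution from spatial infinity, since $\chi,q=O(r^{-3})$ and $\kappa=O(r^{-5})$. \qed

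\subsection{The Liouville theorem}

\noindent\emph{Proof of ii).} We proceed in three steps.

\medskip\noindent{\bf Step 1: an integral equation.} We claim that
\begin{equation}\label{inteq}
\p u=\I(e^u\p u).
\end{equation}
The right side is $O(1/t)$. So each component $h$ of the difference is a free wave with $|h|\le C/t$. Let $\Psi$ be a free wave with Schwartz data whose Fourier transforms have compact support away from $0$. By stationary phase, $\|\Psi(t)\|_{L^1}+\|\Psi_t(t)\|_{L^1}=O(t^{1/2})$. The conserved quantity $\frac d{dt}\int h\Psi-2\int h\Psi_t$ thus has average $O(t^{-1/2})$ on $[t,t+1]$, so it vanishes. Hence the Fourier transform of $h(t)$ is supported at $0$. Being bounded, $h(t)$ is constant in $x$. Then $h$ is affine in $t$, and so $h=0$.

The functions $\I g$ with $|g|\le Ct^{-3}$ are locally equicontinuous, because $E\in L^1_{loc}$ and their tails are uniformly small. By \eqref{inteq}, the gradients of $w_\lambda=w(\lambda\,\cdot)$ are therefore precompact in $C_{loc}$.

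\medskip\noindent{\bf Step 2: $w_\lambda\to0$ in $C^1_{loc}$ as $\lambda\to\infty$.} The hypotheses give $w\le C$ and $L(t)=\pi^2w(0,t)+O(1)$. Since $L$ is nondecreasing, $w(0,t)$ is bounded for $t\ge1$, and $\int_1^\infty\!\int q\|\p w\|^2<\infty$.

Let $\omega$ be a limit of $w_\lambda$. It solves $\Box\omega=2t^{-2}(e^\omega-1)$ and is constant in $\{|x|>t\}$. So it vanishes there, and it is bounded. As a function of $s=\log t$, $\mu=t^{-2}\int\omega\,dx$ is bounded together with its derivative, and
\[
\mu''+3\mu'=g,\qquad g=2t^{-2}\int(e^\omega-1-\omega)\,dx\ge\mu^2/C .
\]
It follows that $g\in L^1(\R)$ and $\mu'(s)=\int_{-\infty}^se^{-3(s-s')}g(s')\,ds'\ge0$. Thus $\mu$ is monotone and square integrable on $\R$. Hence $\mu=0$, $g=0$ and $\omega=0$.

\medskip\noindent{\bf Step 3: conclusion.} Fix $z_0$. By Step 2, $|\nabla u|/|u_t|\to0$ as $t\to\infty$ in $\mathcal C(z_0)$, and $u_t<0$ on $\mathcal C(z_0)\cap\{t\ge t_2\}$ for some $t_2$. Suppose that $u_{x_1}/|u_t|$ has a positive supremum $\beta$ on this set. It is attained at some $z$. The function $h=-\beta u_t-u_{x_1}$ is nonnegative on $\mathcal C(z)$ and positive for large $t$. Then $0=h(z)=\I(e^uh)(z)>0$, which is absurd.

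The same argument applies to $-u_{x_1}$ and $\pm u_{x_2}$, so $\nabla u=0$ on this set. By \eqref{inteq} and Gronwall's lemma, $\nabla u(z_0)=0$. Thus $u$ depends only on $t$. The constant $\frac12u_t^2-e^u$ tends to $0$, and ii) follows. \qed

\section{An upper bound at the ODE rate}\label{s3}

For small $t>0$ we define a level $b(t)$ and an amplitude $c(t)$ by
\[
t^2f'(b(t))=2,\qquad c(t)=\ell(b(t)),\qquad\text{and we put}\quad w=\frac{u-b(t)}{c(t)} .
\]
For $f=e^u$ we have $b=\log(2/t^2)$ and $c=1$. In general $c$ is nonincreasing, $tb'\approx-2c$, and the lack of scale invariance is measured by the small function $\e(t)$ of Lemma \ref{lA}. We use that lemma freely.

Let $u$ be a solution of \eqref{eq}, written in reversed time after a translation and possibly a Lorentz transformation. Differentiating the integral equation and using the Lorentz invariance of $E$, we get
\begin{equation}\label{rep}
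\p u=G+\I\big(1_{t<t_0}f'(u)\p u\big).
\end{equation}
Here $G$ is bounded on any set of points $z$ whose cones $\mathcal C(z)$ meet $\{t=t_0\}$ within a fixed compact subset of $D$. In the situation of Theorem \ref{t2}, $G$ is bounded everywhere.

\begin{prop}\label{p1}
Consider one of the following cases.

{\rm a)} $\Sigma=\{0\}$, and $D$ contains $\{0<t\le t_0,\ |x|\le t^{3/5}\}$.

{\rm b)} $\Sigma=\R^2$, $u$ is as in Theorem \ref{t2}, and $t=0$ corresponds to $\bar T$.

\noindent Then, for some $C_0$ and all small $t$, we have in $\Omega=\{\dist(x,\Sigma)\le t^{2/3}\}$
\begin{equation}\label{typeI}
u\le b(t)+C_0c(t),\qquad|\p u|\le C_0c(t)/t .
\end{equation}
\end{prop}

The main step is an energy estimate near a regular point, which we take as the origin. In Subsections \ref{ss1}--\ref{ss3} we assume that
\begin{equation}\label{S}
\begin{gathered}
u\ge-A\ \text{ is a $C^1$ solution on the compact set }\ \{0\le t\le t_1,\ |x|\le t^{2/3}\},\\
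|u|+|\p u|\le A_1\quad\text{for }t\ge t_1/100 .
\end{gathered}
\end{equation}
Constants $C$ depend only on $f$ and $A$, and $t_1$ is small in terms of $f$ and $A$. Constants $C_1$ may also depend on $t_1$ and $A_1$. We put $\e_0=\e(t_1)$. On each transition interval $[\alpha,\beta]$ of a cut-off function, we take its derivative to be a multiple of $((s-\alpha)(\beta-s))^7$.

Let $\omega$ be the cut-off equal to $1$ on $[0,5]$ and to $0$ on $[6,\infty)$. Let $\bar u(t)$ be the mean of $u(ty,t)$ for the measure $|\omega'(|y|)|\,dy$. We define
\[
Z(t)=b(t)-\bar u(t),\qquad V=\p u+(2c/t,0),
\]
\[
\E_R(t)=\frac1t\int_t^{2t}\!\!\int_{|x|<R\tau}|\p u|^2dx\,d\tau,\qquad
\mathcal D(t)=\int_t^{t_1/2}\!\!\int_{4\tau<|x|<\tau^{3/4}}\frac{\tau^2}{|x|^3}|V|^2dx\,d\tau .
\]
Thus $Z$ measures how far $u$ lies below the ODE solution.

\begin{prop}\label{p2}
For $t\le t_1/100$ we have $\E_6(t)\le C_1c(t)^2$ and $\mathcal D(t)\le C_1c(t)^2+C_1c(t)Z(t)_+$.
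\end{prop}

\subsection{A rough bound}\label{ss1}

\begin{lem}\label{l1}
Let $\delta>0$, and let $\mathsf p=t^{-1}$ or $\mathsf p=t^{-1}\langle y\rangle^{-3}$. Let $\eta\ge0$ be Lipschitz and compactly supported, with $\eta+t|\p\eta|\le C$. If $\e_0\le\delta/8$, then
\[
\iint\mathsf p\,\eta^4F(u)\le\delta\iint\mathsf p\,\eta^4|\p u|^2+C_\delta\iint_{\eta\ne0}\frac{\mathsf p\,c^2}{t^2(1+w_-)^2}.
\]
\end{lem}

\begin{proof}
Testing the equation with $\mathsf p\eta^4(u-b)_+$ gives
\[
\iint\mathsf p\eta^4(u-b)_+f(u)\le2\iint\mathsf p\eta^4|\p u|^2+C\iint_{w>0}\mathsf p\,\eta^2t^{-2}c^2(1+w)^2 .
\]
By \eqref{A4} and Young's inequality, the last term is at most half of the left side plus $C\iint_{w>0,\,\eta\neq0}\mathsf p\,t^{-2}c^2$. By \eqref{A3} and \eqref{A4}, according as $w\ge8/\delta$ or not,
\[
F(u)\le\tfrac\delta4(u-b)_+f(u)+C_\delta t^{-2}c^2(1+w_-)^{-2}.
\]
Here we used $w_-\le C/t$. The lemma follows.
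\end{proof}

Let $q_0=\p_t[\omega(r)]$, so that $q_0\ge2|\nabla\omega(r)|$, and let $\Phi(t,t')=\int_t^{t'}\!\int q_0|\p u|^2$. For $t'\ge4t$, let $\zeta$ rise from $0$ to $1$ on $[t/2,4t]$ and fall to $0$ on $[t',2t']$. We use \eqref{energy} with $\psi=\zeta\omega(r)$, and apply Lemma \ref{l1} to the weights $\zeta q_0$ and $\zeta'_+\omega$. This gives
\begin{equation}\label{flux}
\E_5(t)+\Phi(t,t')\le C\E_6(t')+Cc(t)^2+C\int_t^{t'}c^2P\,\frac{d\tau}\tau,
\end{equation}
where $P(\tau)\le1$ is the mean of $(1+w_-)^{-2}$ over $\{|x|<6\tau\}$. The same argument with the weight $\omega(|x|/(\tau/2+2t))$ and $t'=16t$ gives
\begin{equation}\label{enlarge}
\E_6(t)\le C\E_5(16t)+Cc(t)^2 .
\end{equation}

With $t'=t_1/2$, \eqref{flux} yields $\E_5(t)\le C_1c(t)^2|\log t|$. The same holds about any centre $x_*$ with $|x_*|\le10t^{3/4}$. Local means of $t^2f(u)$ are bounded by those of $t|\p u|$, as one sees by testing the equation with a bump function. Using also Lemma \ref{l1} and \eqref{A4}, we find that
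\begin{equation}\label{rough}
t^2|\p u|^2+t^2|F(u)|+u^2+b^2\quad\text{has mean at most }C_1t^{-1/10}
\end{equation}
on each cylinder $B(x_*,t)\times(t,2t)$ with such a centre.

\subsection{The Lyapunov functional without scale invariance}\label{ss2}

Let $M=1+\sup_{t\le t_1/2}\E_6(t)/c(t)^2$, which is finite by \eqref{S}. We have $t|\bar u'|\le C\|\p u(t)\|_{L^2(|x|<6t)}$. By Poincar\'e's inequality, on $\mathcal B=\{t<\tau<2t,\ |x|<6\tau\}$,
\begin{equation}\label{poin}
\sup_{[t,2t]}|Z-Z(t)|^2+\frac1{|\mathcal B|}\iint_{\mathcal B}|u-b+Z(t)|^2\le CMc(t)^2 .
\end{equation}
The mean of $\tau^2f(u)$ on a fixed interior portion of $\mathcal B$ is at most $C\sqrt M c(t)$, and $(u-b)_+\le C\tau^2f(u)$. Hence
\begin{equation}\label{Zlow}
Z(t)\ge-C\sqrt M\,c(t).
\end{equation}

\begin{lem}\label{l2}
For $t_*\le t_1/100$ and $c_*=c(t_*)$,
\[
\E_6(t_*)+\mathcal D(t_*)\le C(\sqrt M+\e_0M)c_*^2+Cc_*Z(t_*)_++C_1 .
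\]
\end{lem}

\begin{proof}
{\bf Step 0: notation.} We centre the weights at a point $x_*$ with $|x_*|\le t_*/2$, over which we average at the end. So in this proof $y=(x-x_*)/t$ and $\sigma=|x-x_*|-t$, while $\bar u$ is unchanged.

Let $\zeta$ rise on $[t_*/2,4t_*]$ and fall on $[t_1/2,t_1]$. Let $\theta=1$ on $[0,3/2]$ and $\theta=0$ on $[2,\infty)$. Let
\[
m=m_0\Big(\frac{r-1}{(K\e)^2}\Big),
\]
where $m_0$ rises from $0$ to $1$ on $[1,2]$. The constant $K$ is fixed in Step 2, and then $t_1$ is taken so small that $K\e_0\le1/10$.

All weights are understood to be multiplied by $\theta(|x-x_*|t^{-3/4})$. The terms this produces are integrals over the zone $r\approx t^{-1/4}$ of $Ct^{-3}r^{-3}$ times $\bar u^2$ or the quantity in \eqref{rough}. They are at most $C_1\int t^{1/4-1/10}dt/t\le C_1$. The factor also changes $\int k\,dy$ by $O(t^{1/4})=O(\e)$. We omit it from the notation. Put
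\[
\mathcal Q=\iint\zeta mq\|V\|^2,\qquad\mathcal K=\iint\zeta'_+\langle y\rangle^{-3}|\p u|^2,\qquad\varpi=\zeta\e+\sqrt{t|\zeta'|},
\]
\[
\mathcal X=\iint\varpi c\,t^{-2}\langle y\rangle^{-3}|\p u|\,dx\,dt+\int\varpi c\,\big(c+\|\p u(t)\|_{L^2(|x|<6t)}\big)\frac{dt}t .
\]
By \eqref{A1}, $\int\varpi c^2dt/t\le Cc_*^2$. Using the definition of $M$ for $|x|<6t$, and Young's inequality elsewhere, we get for every $\delta>0$
\begin{equation}\label{X}
\mathcal X\le\delta(\mathcal Q+\mathcal K)+C_\delta\sqrt Mc_*^2+C_1 .
\end{equation}
Testing the equation also gives
\begin{equation}\label{mass}
\iint\zeta^{3/4}\e c\,t^{-1}\langle y\rangle^{-3}f(u)\le C\mathcal X+C_1 .
\end{equation}

\noindent{\bf Step 1: the energy identity.} Let $\tilde\chi=\int_r^\infty mk\,ds/s$. It is comparable to $\langle y\rangle^{-3}$, and
\[
\p\tilde\chi=m\,\p\chi+(\nu,0),\qquad|\nu|\le C\e'1_{r\le2}.
\]
We use \eqref{energy} with $\psi=\zeta\tilde\chi$. By Lemma \ref{l1},
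\[
\iint\zeta|\nu||\mathsf e|\le C\e_0Mc_*^2+C_1,\qquad\iint\zeta'\tilde\chi\mathsf e\ge\mathcal K/C-Cc_*^2-C_1 .
\]
With \eqref{square} for $h=2c/t$, and $\int q\,dx=\pi^2t$, we obtain
\begin{equation}\label{st1}
\frac{\mathcal K}C+\mathcal Q\le\iint\zeta m\Big(qF(u)+\frac{2c}t\langle\p\chi,\p u\rangle\Big)+2\pi^2\!\int\zeta c^2\frac{dt}t+C(1+\e_0M)c_*^2+C_1 .
\end{equation}

\noindent{\bf Step 2: replacing $F(u)$ by a linear term.} Let $\hat b$ and $\hat c$ be the values of $b$ and $c$ at $\hat t=\min(\sigma,t)$, and let
\[
\tilde c=\theta(r)c(\sigma)+(1-\theta(r))c(t).
\]
By \eqref{A3} at $\hat t$, we have $F(u)\le\hat cf(u)+\e(u-\hat b)_+f(u)+C$. Moreover $\hat c\le\tilde c+C\e c1_{3/2<r<2}$. Since $f\ge0$ and $m\le1$, \eqref{mass} gives
\begin{equation}\label{st2}
\iint\zeta mqF(u)\le\iint\zeta q\tilde c\,\Box u+\mathcal N+C\mathcal X+C_1,\qquad\mathcal N=\iint h\,(u-\hat b)_+f(u),\quad h=\zeta\e mq .
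\end{equation}

Let $\gamma=\sqrt{1-r^{-2}}$. Writing $\xi$ and $\eta$ in null components shows that
\[
|\langle\xi,\eta\rangle|\le2\gamma^{-1}\|\xi\|\|\eta\|,\qquad\|\p\sigma\|\le\gamma,\qquad\|\p r\|\le r\gamma/t .
\]
On the support of $m$ we have $\gamma\ge K\e$, $\hat t\approx t\gamma^2$ and $c\le\hat c\le Cc$. We also have there
\[
\|\p\hat b\|\le\frac{Cc}{t\gamma},\qquad\|\p h\|\le C\e q\sqrt{\zeta m}\,\frac{\zeta^{3/8}}{t\gamma},
\]
with constants independent of $K$. Therefore, integrating over $\{u>\hat b,\ m>0\}$,
\[
\mathcal N=-\iint\big\langle h\,\p(u-\hat b)+(u-\hat b)\p h,\ \p u\big\rangle\le C\iint\frac{\e q}\gamma\Big(\zeta m\|V\|^2+\zeta^{3/4}\frac{(c+u-\hat b)^2}{t^2\gamma^2}\Big).
\]
On that set, \eqref{A4} at $\hat t$ gives $(c+u-\hat b)^2\le Cc\,t^2\gamma^4f(u)$. Since $\gamma q=t^{-1}r^{-3}$, we conclude from \eqref{mass} that $\mathcal N\le CK^{-1}\mathcal Q+C\mathcal X+C_1$. We fix $K$ so that $CK^{-1}\le1/2$.

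\medskip\noindent{\bf Step 3: the linear terms.} Let $a=\zeta c$. It remains to estimate $(\Lambda,u)$, where
\[
\Lambda=\Box(\zeta q\tilde c)-\Div\Big(\frac{2a}tm\,\p\chi\Big).
\]
Put $q_1=\theta q$ and $q_2=(1-\theta)q$. By \eqref{key},
\begin{gather*}
\Lambda=\p_t\big(a'q_2+2\zeta'c(\sigma)q_1\big)+\Lambda_0,\\
\Lambda_0=\zeta\big[\Box(c(\sigma)q_1)-c(t)\Box q_1\big]-\zeta''c(\sigma)q_1+a'\Big(\p_tq_2-\frac{2q}t\Big)+\Div\Big(\frac{2a}t(1-m)\p\chi\Big).
\end{gather*}
We claim that $\Lambda_0$ is a function, radial about $x_*$ and supported in $\{r\ge1\}$, with
\begin{equation}\label{L0}
\int_{r\le2}|\Lambda_0|\,dx\le\frac{C\varpi c}t,\qquad|\Lambda_0|\le\frac{C\varpi c}{t^3r^5}\quad\text{for }r\ge2 .
\end{equation}

We have $t|a'|+t^2|\zeta''|c\le C\varpi c$. This handles the two middle terms, and also the region $r\ge2$, where $\Lambda_0=-a'\kappa/t^2$.

For the first term, write $\mathsf r=|x-x_*|$ and $q_1=\mathsf r^{-1/2}\sigma_+^{-1/2}g$, where $g$ is smooth and constant on $\{\sigma=0\}$. For any $H\in L^1_{loc}(\R)$,
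\[
\Box\big(\mathsf r^{-1/2}gH(\sigma)\big)=H(\sigma)\Box(\mathsf r^{-1/2}g)-2\mathsf r^{-1/2}(g_t+g_{\mathsf r})H'(\sigma)
\]
in distributions, and $g_t+g_{\mathsf r}$ is a smooth multiple of $\sigma$. We take $H=\sigma_+^{-1/2}c(\sigma)$ and $H=\sigma_+^{-1/2}$. The bracket is then bounded by
\[
C\big(|c(\sigma)-c(t)|+\sigma|c'(\sigma)|\big)q/t^2\le C\e c\,(r-1)^{-1/4}q/t^2 .
\]

Finally, with $\p_t$ taken at fixed $y$, the last term of $\Lambda_0$ equals
\[
2t^{-3}\Big[k\,t\p_t\big(a(1-m)\big)-a\operatorname{div}_y\big((1-m)k\gamma^2y\big)\Big].
\]
This is $O((a+t|a'|)t^{-3}k)$, and it is supported in $\{r-1\le2(K\e)^2\}$, where $\int k\,dy\le C\e$. So \eqref{L0} holds.

\smallskip

Write $u=\bar u+\tilde u$. For $1\le r\le2$, the circular means of $\tilde u$ about $x_*$ are bounded by $C\|\nabla u(t)\|_{L^2(|x|<6t)}$. Also $\int_{r\ge2}r^{-5}|\tilde u|\,dy\le C\int\langle y\rangle^{-4}t|\nabla u|\,dy$. Hence
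\[
|(\Lambda,\tilde u)|\le C\mathcal X+2\mathcal S+C_1,\qquad\mathcal S=\iint\zeta'_+c(\sigma)q_1|u_t| .
\]
Since $\bar u$ depends only on $t$,
\[
(\Lambda,\bar u)=\int\bar u'\Big[\frac{2a}t\int mq\,dx-\frac d{dt}\int\zeta q\tilde c\,dx\Big]dt=\int\bar u'\big[\pi^2a+O(\varpi c)\big]dt .
\]
As $2c/t=-b'+O(\e c/t)$, it follows that
\[
(\Lambda,\bar u)+2\pi^2\!\int\zeta c^2\frac{dt}t\le\pi^2\!\int(\zeta'c+\zeta c')Z\,dt+C\mathcal X\le Cc_*Z(t_*)_++C\sqrt Mc_*^2+C\mathcal X+C_1 .
\]
In the last step we used \eqref{poin}, \eqref{Zlow} and $c'\le0$.

\medskip\noindent{\bf Step 4: averaging over the centre.} We insert Steps 2 and 3 into \eqref{st1} and absorb $\mathcal X$ by \eqref{X}. Since $\E_6(t_*)+\mathcal D(t_*)\le C(\mathcal K+\mathcal Q)$, we get the lemma with an extra term $C\mathcal S$. For $t\le4t_*$, the average of $c(\sigma)q_1$ over $|x_*|\le t_*/2$ is at most $Cc_*t_*^{-1}1_{|x|\le3t}$. So the average of $\mathcal S$ is at most $C\sqrt Mc_*^2$.
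\end{proof}

\subsection{Proof of Proposition \ref{p2}}\label{ss3}

By Lemma \ref{l2}, it suffices to show that $M\le C_1$. We may assume that $M$ is large in terms of $t_1$ and $A_1$. Put $N=\e_0M$. Then $\sqrt M\le N$, the ratio $M/N^2$ is small, and Lemma \ref{l2} gives
\begin{equation}\label{good}
\E_6(t)\le CNc(t)^2\quad\text{whenever }t\le t_1/2\text{ and }Z(t)\le CNc(t).
\end{equation}

Fix $t\le t_1/100$, and let $\tau_j=2^jt$, $c_j=c(\tau_j)$ and $z_j=Z(\tau_j)/c_j$. Let $J$ be the first index with $z_J\le N$; by \eqref{S}, $\tau_J\le t_1/50$. If $J\le1$, then \eqref{poin} shows that \eqref{good} applies at $t$. Assume that $J\ge2$. For $j<J$, \eqref{poin} and Chebyshev's inequality give
\begin{equation}\label{Pj}
\int_{\tau_j}^{\tau_{j+1}}P\,\frac{d\tau}\tau\le\frac{CM}{z_j^2}\le\frac{CM}{N^2}.
\end{equation}

Group the indices $j<J$ according to the integer $l\ge0$ for which $2^{-l-1}<c_j/c_0\le2^{-l}$. Let $i-1$ be the last index of a group, and let $j$ belong to that group. By \eqref{flux} and \eqref{Pj},
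\[
\Phi(\tau_j,\tau_i)\le Cc_j^2\big(M+(i-j)M/N^2\big).
\]
By the definition of $\bar u$, we have $|\bar u(\tau_j)-\bar u(\tau_i)|^2\le C(i-j)\Phi(\tau_j,\tau_i)$. On the other hand, $b(\tau_j)-b(\tau_i)\ge c_j(i-j)/2$. Together with \eqref{Zlow} at $\tau_i$, this shows that
\[
z_j\ge(i-j)/4\qquad\text{as soon as }i-j\ge CM .
\]
The sum of $M/z_j^2$ over the group is therefore at most $CM^2/N^2+C\le C\e_0^{-2}$. Summing over $l$, we get $\int_t^{\tau_J}c^2P\,d\tau/\tau\le C\e_0^{-2}c(t)^2$.

Now \eqref{flux} with $t'=\tau_J$, and \eqref{good} at $\tau_J$, give $\E_5(t)\le C(N+\e_0^{-2})c(t)^2$. By \eqref{enlarge},
\[
M\le C\e_0M+C\e_0^{-2}.
\]
Since $C$ does not depend on $t_1$, we may assume that $C\e_0\le1/2$. Hence $M\le C_1$. \qed

\subsection{Pointwise bounds}

\begin{lem}\label{l3}
Let $\Omega\subset\{0<t\le t_0\}$ contain $\mathcal C(z)\cap\{t\le t_0\}$ for each $z\in\Omega$. Assume that \eqref{rep} holds on $\Omega$ with $G$ bounded, and that $u$ and $\p u$ are bounded away from $t=0$. Assume also that
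\begin{equation}\label{L3}
\|f(u)\|_{L^3(\Delta)}\le C_2c(s)/s,\qquad\|f'(u)\|_{L^3(\Delta)}\le C_2/s
\end{equation}
on all sets $\Delta=\mathcal C(z)\cap\{s\le t'\le\min(2s,t_0)\}$ with $z=(x,t)\in\Omega$ and $s\ge t$. Then \eqref{typeI} holds in $\Omega$ for small $t$, with $C_0$ depending only on $C_2$ and $f$.
\end{lem}

\begin{proof}
Let $E_h$ be a mollification of $E$ at scale $h=\vartheta t$, by a kernel supported in the light cone. On the set $\Delta$ with $s=2^jt$, the kernels centred at $z$ satisfy
\[
\|E-E_h\|_{L^{3/2}}+h\|\p E_h\|_{L^{3/2}}\le Cs(h/s)^{1/6},
\]
because $E$ has an inverse square root singularity. Split $E=(E-E_h)+E_h$ in \eqref{rep}, and integrate by parts in the second piece. With $S(t)=\sup_{\Omega\cap\{t'\ge t\}}|\p u|$, summation over $j$ gives
\[
|\p u(z)|\le CC_2\vartheta^{1/6}S(t)+C_\vartheta C_2c(t)/t+O(1).
\]
For small $\vartheta$ this proves the gradient bound. By \eqref{L3} and \eqref{A4}, $w$ is bounded above at some point of the set $\Delta$ with $s=t$. The bound on $u(z)$ follows.
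\end{proof}

\noindent\emph{Proof of Proposition \ref{prop:dummy}.}\label{prop:dummy}%
\ignorespaces\ (This is Proposition \ref{p1}.) Constants may now depend on $u$. Decrease $t_0$, let $t_1=t_0/2$, and write $Q(z,\rho)=B(x,\rho)\times(t-\rho,t+\rho)$. Let $z=(x,t)\in\Omega$ with $t$ small, and let $\rho\le t/4$. Assumption \eqref{S} holds, with uniform constants, both with origin $z$ and with origin $(x,t-3\rho)$. The second choice and Proposition \ref{p2} give
\begin{equation}\label{morrey}
\iint_{Q(z,\rho)}|\p u|^2\le C\rho\,c(\rho)^2 .
\end{equation}

\noindent{\bf Step 1: at a smaller scale, $u$ is far below the ODE level.} Take $z$ as the origin, with coordinates $(x',\tau)$. For dyadic $\lambda\le t/4$, consider the set
\[
\{\lambda/2<|x'|<\lambda,\ \ \lambda/R<\tau<2\lambda/R\}.
\]
On it, $\iint(2c/\tau)^2\ge R\lambda c(\lambda)^2$, while $\iint|\p u|^2\le C\lambda c(\lambda)^2$ by \eqref{morrey}. For a large fixed $R$ we deduce that $\iint|V|^2\ge\lambda c(\lambda)^2$. So each such $\lambda\ge R\rho$ contributes at least $R^{-2}c(t)^2$ to $\mathcal D(\rho)$.

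Let $\rho=\vartheta t$. For fixed $\vartheta$ and small $t$ we have $c(\rho)\le2c(t)$, so Proposition \ref{p2} gives
\[
Z(\rho)\ge\big(C^{-1}|\log\vartheta|-C\big)c(\rho).
\]

\noindent{\bf Step 2: removing the time average.} Let $U=(u(z+\rho\,\cdot)-b(\rho))/c(\rho)$ on $Q(0,1)$. Then $0\le\Box U\le2e^U+1$ and $\|\p U\|_{L^2}\le C$. By Step 1, \eqref{morrey} on $Q(z,8\rho)$ and the trace inequality, the mean of $U(\tau)$ on any disc $B(0,s)$, $1/2\le s\le1$, is at most $-K_0$. Here $K_0\to\infty$ as $\vartheta\to0$.

Choose $\tau_0\in(-\frac14,-\frac18)$ with $\|\p U(\tau_0)\|_{L^2(B(0,1))}\le C$. For $\tau_0\le\tau\le\frac18$, let $X(\tau)$ be the $L^2$ norm of $\p U(\tau)$ on $B(0,1-\tau+\tau_0)$. The energy inequality and the Moser--Trudinger inequality give
\[
X(\tau)\le C+C\int_{\tau_0}^\tau e^{-K_0+CX^2}.
\]
We fix $\vartheta$ small. By continuity $X\le C$, so $e^U$ is bounded in $L^3(Q(0,1/8))$.

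For small $s$, each set $\Delta$ in Lemma \ref{l3} is covered by a bounded number of cylinders $Q(z',\vartheta t'/8)$ with $z'\in\Omega$. So \eqref{L3} follows from \eqref{A4}, and Lemma \ref{l3} concludes the proof. \qed

\section{Proof of Theorem \ref{t2} and Theorem \ref{t3}}\label{s4}

\subsection{Limits of rescaled solutions}

For points $z_n$ and scales $\lambda_n\to0$, put
\[
u_n(z)=\log2+\frac{u(z_n+\lambda_nz)-b(\lambda_n)}{c(\lambda_n)},
\]
defined on the rescaled domain $D_n$. By \eqref{A5}, $\Box u_n=f_n(u_n)$, where $f_n$ and $f_n'$ tend to the exponential locally uniformly. We write $W_T=\log(2/(t+T)^2)$.

Suppose that $z_n$ lies on $\{t=0\}$, and that \eqref{typeI} holds uniformly on the cones $z_n+\Gamma_R$, where $\Gamma_R=\{|x|\le Rt,\ 0<t\le t_0\}$ and $R\ge1$. By \eqref{rep}, we have $\p u_n=o(1)+\I g_n$, with $g_n$ locally bounded and $|g_n|\le Ct^{-3}$ for $t\ge1$. As in Section \ref{s2}, along a subsequence one of the following holds in $\{|x|\le Rt\}$:
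\begin{itemize}
\item $u_n\to-\infty$ and $\p u_n\to0$ locally uniformly;
\item $u_n\to W$ in $C^1_{loc}$, where $\Box W=e^W$, $|\p W|^2+e^W\le C(C_0)t^{-2}$, and $W$ satisfies \eqref{inteq}.
\end{itemize}
If the bound holds for every $R$ with the same $C_0$, then by Theorem \ref{t1} the limit is $-\infty$ or $W_T$ with $T\ge0$.

\begin{lem}\label{l4}
{\rm a)} Suppose that on the disc $\{t=1,\ |x|\le3/2\}$, either $(u_n,\p u_n)\to(W_T,\p W_T)$ with $T>0$, or $u_n\to-\infty$ with $\p u_n$ bounded. Then, for some $\delta>0$ and large $n$, the set $\{|x|<t+\delta,\ t\le1\}$ lies in $D_n$, and $u_n\le C$ on it.

{\rm b)} Suppose that $u_n\to W_0$ in $C^1_{loc}(\{t>0\})$. Then no sequence of points of $D_n$ converges to a point with $t<0$.
\end{lem}

\begin{proof}
We use Poisson's formula from the time $t=1$.

a) Take $\delta<1/2$, and also $\delta<T$ in the first case. On the given set, the free part of $u_n$ converges uniformly to that of $W_T$, or to $-\infty$. By Gronwall's lemma and \eqref{A4}, $u_n\le C$ on the part of this set which lies in $D_n$. The continuation criterion gives the claim.

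b) Suppose that points $z_n'\in D_n$ converge to a point with $t=-2\delta<0$. By \eqref{A5}, the rescaled ODE solution which blows up at $t=-\delta$ converges to $W_\delta$. At $t=1$ we have $W_\delta<W_0$ and $-\p_tW_\delta<-\p_tW_0$. So, for large $n$, its free part lies below that of $u_n$ in $\mathcal C(z_n')\cap\{t\le1\}$. Since $E\ge0$, and $f_n$ is increasing in the relevant range, the solutions are ordered in the same way. Then $u_n$ is unbounded on a compact subset of $D_n$, which is absurd.
\end{proof}

\noindent\emph{Proof of Theorem \ref{t2}.} Let $z_n=(x_n,0)$ and $\lambda_n\to0$ be arbitrary. By Proposition \ref{p1}, every limit is $-\infty$ or some $W_T$. Evaluating at $(0,1)$, we get, uniformly in $x$,
\[
u\le b+o(c),\qquad t|u_t|\le(2+o(1))c,\qquad t|\nabla u|=o(c).
\]
The solution is bounded below, so it is unbounded above as $t\to0$. Given $\lambda_n$, we can therefore choose $x_n$ with $\sup_{0<t<1}u_n(0,t)\ge n$. By Lemma \ref{l4} a), the limit is then $W_0$. So the first two bounds are attained asymptotically, and we conclude by \eqref{A5}. \qed

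\medskip

\noindent\emph{Proof of Theorem \ref{t3} i) and iii).} In i), move $(x_0,T(x_0))$ to the origin, make the tangent plane of $\phi$ horizontal by a Lorentz transformation, and reverse time. Near the origin $D$ contains $\{t>C|x|^2\}$, so Proposition \ref{p1} applies. Take $z_n=0$. Since $0\notin D$, Lemma \ref{l4} a) shows that every limit is $W_0$. By \eqref{A5} this is \eqref{profile}, with $d=\nabla\phi(x_0)$. Lemma \ref{l4} b) gives $T(x)\le T(x_0)+d\cdot(x-x_0)+o(|x-x_0|)$, and the opposite inequality holds by assumption.

For iii), let $x_0$ be non-characteristic and let $\delta_0<\delta<1$. For small $h>0$, the function $T(x)+\delta\sqrt{|x-x_0|^2+h^2}$ has a local minimum within distance $O(h)$ of $x_0$. By i), this minimum is an ODE point. \qed

\subsection{Regularity of the blow-up surface}

In the next two lemmas the origin is a point of the blow-up surface, and $z_n=0$.

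\begin{lem}\label{l5}
Assume that $\Gamma_3\subset D$ and that \eqref{typeI} holds in $\Gamma_3$. Assume that some limit $W$ satisfies $\nabla W=0$ and $W_t<0$ in $\{|x|\le t\}$. Then $u(z)\to\infty$ as $z\to0$ in $D$. Moreover, for every $R\ge3$ there is a neighbourhood of the origin in which $R|\nabla u|<-u_t$ on $D$, and in which $\p D$ is a graph with Lipschitz constant at most $1/R$.
\end{lem}

\begin{proof}
Let $\mathcal U=\{|x|\le t+\delta,\ t\le1\}$, which is a neighbourhood of the origin. Poisson's formula and $f\ge0$ give $u_n\ge-C$ on $D_n\cap\mathcal U$. Since $c=o(b)$, this proves the first claim, and $f_n'(u_n)>0$ there for large $n$.

Let $Y$ be a constant vector field with $Yt<0$. By \eqref{rep}, on $D_n\cap\mathcal U$,
\[
Yu_n=H+o(1)+\I\big(1_{t<1}f_n'(u_n)Yu_n\big),\qquad H=\I(1_{t>1}e^WYW).
\]
The function $H$ is continuous, and it is positive on $\{|x|\le t\le1\}$. So it is positive on $\mathcal U$ if $\delta$ is small. By iteration, $Yu_n>0$ on $D_n\cap\mathcal U$ for large $n$. Finitely many such $Y$ give $R|\nabla u|<-u_t$ near the origin.

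Fix $t_2$ so small that this holds on $D\cap\{|x|\le4t_2,\ |t|\le t_2\}$. Let $z'=(x',t')\in D$ with $|z'|\le t_2/20$. For $0\le s\le t_2-t'$, consider the convex sets
\[
\mathcal V_s=\Big\{t'+s+\max\Big(\frac{|x-x'|}R,\frac{|x-x'|}2-\frac{t_2}4\Big)\le t\le t_2\Big\}.
\]
Their faces $\{t=t_2\}$ lie in $\Gamma_3$. The set of $s$ with $\mathcal V_s\subset D$ is nonempty and open. For such $s$, monotonicity gives $u\le u(z')$ on $\mathcal V_s$.

This set is also closed. Indeed, at its infimum, every lateral boundary point of $\mathcal V_s$ with $t<t_2$ is the vertex of a small cone of aperture $3/2$ in which $u$ is bounded. By \eqref{rep}, $\p u$ is bounded there too, so Lemma \ref{l4} a) shows that this point lies in $D$. Hence $\mathcal V_0\subset D$ for all such $z'$, which gives the Lipschitz bound.
\end{proof}

\begin{lem}\label{l6}
Let $R\ge1$. Assume that $\Gamma_{10R}\subset D$, and that $u$ is large and $2|\nabla u|\le-u_t$ there. Then \eqref{typeI} holds in $\Gamma_R$ for small $t$, with $C_0$ independent of $R$.
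\end{lem}

\begin{proof}
Let $z=(x,t)\in\Gamma_R$. By monotonicity, $u\ge u(z)$ on $B(x,t/2)\times\{3t/4\}$. By Poisson's formula and $|\nabla u|\le-u_t$, the free wave issued from this disc is at least $u(z)$. By comparison, the solution of the ODE with data $(u(z),0)$ exists for a time at least $t/2$. If $w(z)\ge1$, then \eqref{A4} bounds its lifespan by $Ct/w(z)$. So $w(z)\le C$, and we apply \eqref{A4} and Lemma \ref{l3}.
\end{proof}

\noindent\emph{Proof of Theorem \ref{t3} ii).} At an ODE point, Lemma \ref{l5} applies in the frame where the tangent plane is horizontal. Take $R=1000$ in that lemma, and move the origin to any nearby point of the blow-up surface. By Lemma \ref{l6}, \eqref{typeI} holds in $\Gamma_{10}$.

By Lemma \ref{l4} a), no limit at this point is $-\infty$. So the set $\mathcal T$ of limits is compact in $C^1_{loc}$, and it is invariant under $W\mapsto W(\lambda\,\cdot)+2\log\lambda$. Each $W\in\mathcal T$ satisfies $1000|\nabla W|\le-W_t$. Moreover $W_t<0$: otherwise \eqref{inteq} would make $W$ constant in a cone, contrary to $\Box W>0$.

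Let $\beta$ be the maximum of $W_{x_1}/|W_t|$ over $W\in\mathcal T$ and $|x|\le t$. It is attained, by compactness and scaling. For a maximizer, $-\beta W_t-W_{x_1}$ is nonnegative in $\{|x|\le t\}$ and vanishes at some point $z$. By \eqref{inteq} it vanishes on $\mathcal C(z)$. Rescaling with $\lambda\to\infty$, we find elements of $\mathcal T$ for which it vanishes on all of $\{|x|\le t\}$. They form a compact invariant subset, on which we repeat the argument with $x_2$. We obtain $W\in\mathcal T$ for which $\nabla W/W_t$ is constant in $\{|x|\le t\}$, of norm at most $10^{-3}$.

After a small Lorentz transformation, Lemma \ref{l5} applies at the new origin. So $T$ is strictly differentiable there. By Lemma \ref{l6}, \eqref{typeI} holds in every $\Gamma_R$ with the same $C_0$. By Theorem \ref{t1} and Lemma \ref{l4} a), every limit is $W_0$, so the point is an ODE point. Thus $\mathcal R$ is open. Since $T$ is strictly differentiable at every point of $\mathcal R$, it is $C^1$ there. \qed

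\appendix
\section{An elementary lemma}

\begin{lem}\label{lA}
Assume {\rm(H)}. For small $t$ there is a $C^1$ function $\e(t)\ge t^{1/8}$, with $\e(0^+)=0$, such that $\e$ and $\e'$ vary by a bounded factor on each interval $[t,2t]$, and
\begin{gather}
0\le t\e'\le\e,\qquad\int_t^{t_1}\e c^2\,\frac{d\tau}\tau\le Cc(t)^2,\label{A1}\\
2c\le-tb'\le2c(1+2\e),\qquad0\le-tc'\le3\e c .\label{A2}
\end{gather}
Moreover $c=o(b)$, and $b=O(t^{-\delta})$ for every $\delta>0$. For $u=b+cw\ge-A$,
\begin{gather}
-C\le F(u)\le\big(c+\e(u-b)_+\big)f(u)+C,\label{A3}\\
\begin{gathered}
t^2f(u)\le2ce^w+Ct^2,\qquad t^2|f'(u)|\le2\max(e^w,e^{w/2})+Ct^2,\\
t^2f(u)\ge2c(1+w/3)^3\quad\text{if }w\ge0 .
\end{gathered}\label{A4}
\end{gather}
As $t\to0$, locally uniformly in $w$,
\begin{equation}\label{A5}
\begin{gathered}
t^2f(b+cw)/c\to2e^w,\qquad t^2f'(b+cw)\to2e^w,\\
v=b+o(c),\qquad tv'\sim-2c,\qquad\ell(v)\sim c .
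\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
For large $u$, the function $\ell$ is concave, nondecreasing and $o(u)$, and
\[
(\log f)'=1/\ell,\qquad(\log f')'=(1-\ell')/\ell,\qquad(\ell f)'=(1+\ell')f .
\]
So $b$ is well defined and $t^2f(b)=2c$. With $\e_1(t)=\ell'(b(t))$, we have $tb'=-2c/(1-\e_1)$ and $tc'=\e_1tb'$. The function $\e_1$ is nondecreasing. Extend it by a constant for large $t$, and put
\[
\e(t)=t^{1/8}+\frac18\int_\R e^{-|s|/8}\e_1(te^s)\,ds .
\]
Then
\[
8t\e'=t^{1/8}+\int_\R e^{-|s|/8}\,d_s\e_1(te^s),\qquad \e_1\le\e\le2\e_1+8t\e' .
\]
This gives \eqref{A1}, \eqref{A2} and the statements around them.

Next, for large $u$ we have $F\le\ell f+C$ and $\ell(u)\le c+\e_1(u-b)_+$, which gives \eqref{A3}. Integrating $(\log f)'$ and $(\log f')'$ from $b$ gives \eqref{A4} and the first line of \eqref{A5}. Finally, l'H\^opital's rule gives $F\sim\ell f$ and $t\sim2\ell(v)/\sqrt{2F(v)}$. Hence $t^2f'(v)\to2$ and $tv'\sim-2\ell(v)$, and the rest of \eqref{A5} follows.
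\end{proof}

\end{document}
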